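\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmks}[thm]{Remarks}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\D{\mathbb D}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Sp{\mathbb S}
\def\Z{\mathbb Z}
\def\HH{\mathbf H}
\def\calX{\mathcal X}
\def\Diff{\mathrm{Diff}}
\def\Hom{\mathrm{Hom}}
\def\SU{\mathrm{SU}}
\def\id{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\form}[1]{\langle #1\rangle}

\begin{document}

\title[Homological instability in high dimensions]{Homological instability for unitary groups and moduli spaces of high dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
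Moduli spaces of manifolds of dimension $2n\geq 6$ satisfy homological stability when the fundamental group is trivial, by Galatius--Randal-Williams, or virtually polycyclic, by Friedrich. We show that homological stability is false for general fundamental groups. For every $n\geq 3$ we construct a compact domain $W\subset\R^{2n}$ with virtually free fundamental group such that stabilisation by $\Sp^n\times\Sp^n$ is neither injective nor surjective on $H_k(B\Diff_\partial(W\#g(\Sp^n\times\Sp^n));\Q)$, for every $k\geq1$ and every $g\geq 2$. The unstable classes are detected by new homomorphisms from unitary groups over the group ring to $\Z$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

A sequence of spaces $X_0\to X_1\to\cdots$ is homologically stable if, for each $k$, all but finitely many of the maps are isomorphisms on $H_k$. For moduli spaces of even-dimensional manifolds the homology of the colimit has a homotopy-theoretic description with no restriction on the fundamental group \cite{GRW2}. Stability is what turns this into information about individual manifolds, and the known stability theorems do restrict the fundamental group. In this paper we show that some restriction is necessary.

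One group serves for all our results. Let $G$ be the group of order $54$ with generators $x,y,z,\sigma$, where $z$ is central and
\[x^3=y^3=z^3=\sigma^2=1,\qquad yx=zxy,\qquad \sigma x\sigma=x^{-1},\qquad \sigma y\sigma=y^{-1}.\]
It contains $C=\langle z,\sigma\rangle\cong\Z/6$. Taking two copies $G_1,G_2$ of $G$ we put
\begin{equation}\label{EqGroup}
\pi:=G_1*_CG_2,\qquad \Pi:=\pi*\pi'*\langle t\rangle,
\end{equation}
where $\pi'$ is a second copy of $\pi$ and $\langle t\rangle$ is infinite cyclic. The group $\Pi$ is finitely generated and virtually free.

\subsection{Unitary Groups}

Let $H$ be the hyperbolic quadratic module over a ring with involution. Mirzaii--van der Kallen \cite{MvdK} proved homological stability for the unitary groups $U(H^g)$ when the ring has finite unitary stable rank, and Friedrich \cite[Thm.~B]{Friedrich} extended this to $U(M\oplus H^g)$ for arbitrary $M$. The hypothesis holds for integral group rings of virtually polycyclic groups \cite[Thm.~7.3]{CS}. For virtually free groups the conclusion can fail already in degree one.

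\begin{thma}
Let $\eps=\pm1$ and let $H$ be the hyperbolic $\eps$-quadratic module over $\Z[\Pi]$. For every $g\geq2$ the map
\[H_1(U(H^g);\Q)\longrightarrow H_1(U(H^{g+1});\Q)\]
has kernel of dimension at least $g$ and cokernel of dimension at least $g+1$.
\end{thma}

There are two steps. One is to find decompositions $H^g\cong M\oplus H$ in which $M$, although stably hyperbolic and of arbitrarily large rank, is positive definite with respect to a certain infinite-dimensional representation. Such a decomposition gives an automorphism which is the identity on $M$ and multiplies the basis of $H$ by $t$. After one stabilisation it is conjugate to the automorphism obtained in the same way from $H^{g-1}\oplus H$.

The main step is to separate these automorphisms in the abelianisation of $U(H^g)$. We construct a simply-connected complex whose vertices are ways of spreading out a hermitian form over the Bass--Serre tree of $\Pi$. The negative part of the form then behaves like a configuration of particles on the quotient graph. We count how often a particle travels around the loop $t$ while all other particles are invisible to the chosen representation.

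Our treatment of modules descends from Bergman's work on coproducts of rings \cite{Bergman}, which Nicholson \cite{Nicholson} used to produce stably free modules of any given rank without free summands. The extremal point argument in Lemma~\ref{LemSubmodule} is a variant of those of Hog-Angeloni \cite{HA} and Avramidi--Delzant \cite{AD}. The complex is modelled on spaces of norms \cite{GI} and on Outer space \cite{CV}; compare \cite{Haettel} for a related treatment of self-dual norms over local fields.

\subsection{Moduli Spaces of Manifolds}

Write $W_g:=\#_g(\Sp^n\times\Sp^n)$. For a compact connected smooth $2n$-manifold $W$ with non-empty boundary, $\Diff_\partial(W)$ denotes the group of diffeomorphisms which are the identity near $\partial W$. Attaching $([0,1]\times\partial W)\#W_1$ defines the stabilisation map
\[s\colon B\Diff_\partial(W\#W_g)\longrightarrow B\Diff_\partial(W\#W_{g+1}).\]
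For $2n\geq6$ this map is a homology isomorphism in a range growing linearly with $g$ if $W$ is simply-connected, by Galatius--Randal-Williams \cite{GRW1}, and more generally if $\Z[\pi_1(W)]$ has finite unitary stable rank, by Friedrich \cite[Thm.~C]{Friedrich}. Konno--Lin \cite{KL} used gauge theory to show that stability fails in dimension four. As far as we know, no failure of stability for this sequence has been found in any higher dimension.

\begin{thmb}
For every $n\geq3$ there is a compact connected smooth $2n$-dimensional submanifold $W\subset\R^{2n}$, with connected boundary and fundamental group $\Pi$, such that for all $k\geq1$ and all $g\geq2$ the map
\[s_*\colon H_k(B\Diff_\partial(W\#W_g);\Q)\longrightarrow H_k(B\Diff_\partial(W\#W_{g+1});\Q)\]
has kernel of dimension at least $g$ and cokernel of dimension at least $g+1$.
\end{thmb}

Thus there is no stable range in any positive degree. The case $k=1$ says that the abelianisations of the mapping class groups of $W\#W_g$ never stabilise. The same proof applies to homeomorphism groups, for which stability in the simply-connected case is due to Kupers \cite{Kupers}. Our construction uses the torsion in $\Pi$, and it does not decide whether stability holds for free fundamental groups.

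\section{Hermitian Modules over Virtually Free Groups}\label{SecHermitian}

In this section $\pi$ and $\pi'$ may be the fundamental groups of any two finite graphs of finite groups, and $\Pi=\pi*\pi'*\langle t\rangle$. Join the two graphs by an edge and add a loop for $t$, both with trivial edge group. Let $T$ be the Bass--Serre tree \cite{Serre}, with edges of length one and metric $d$. It is locally finite, and $\Pi$ acts on it properly and cocompactly. There is an edge $I$ over the loop with endpoints $tv$ and $v$, which we identify with $[0,1]$ in this order. Its stabiliser is trivial.

We write $\Pi_Z$ for the stabiliser of a point or subset $Z$. Every non-trivial finite subgroup of $\Pi$ is conjugate into exactly one of $\pi$ and $\pi'$. We say that a finite subgroup \emph{belongs to $\pi$} if it is non-trivial and conjugate into $\pi$.

All modules are left modules. For a $\C[\Pi]$-module $P$ let $P^\vee$ be the space of linear maps $\ell\colon P\to\C$ such that, for each $p\in P$, we have $\ell(\gamma p)=0$ for all but finitely many $\gamma\in\Pi$. A \emph{hermitian module} is a finitely generated projective $\C[\Pi]$-module $P$ with a $\Pi$-invariant hermitian form $b\colon P\times P\to\C$ for which $p\mapsto b(-,p)$ is a bijection $P\to P^\vee$. Its automorphism group is $U(P)$. Orthogonal sums and orthogonal summands of hermitian modules are hermitian modules. The basic example is
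\[\HH=\C[\Pi]\otimes\C^2,\]
where $\C^2$ has a form of signature $(1,1)$ and the subspaces $\gamma\otimes\C^2$ are mutually orthogonal. It has the automorphism $\theta(\gamma\otimes h)=\gamma t\otimes h$.

If a finite group preserves a non-degenerate hermitian form on a finite-dimensional space $E$, then $E$ is an orthogonal sum $E^+\oplus E^-$ of a positive definite and a negative definite subrepresentation. The isomorphism class of the \emph{negative part} $E^-$ is well defined, and is constant along paths of non-degenerate invariant forms.

We fix a non-zero complex representation $\Omega$ of $\Pi$, possibly of infinite dimension.

\begin{defn}
A hermitian module $P$ is \emph{$\Omega$-positive of type $a\in\Q$} if it is an orthogonal sum of finite-dimensional subspaces $P_u$, indexed by the vertices $u$ of $T$, with $\gamma P_u=P_{\gamma u}$ and
\[\Hom_{\Pi_u}(P_u^-,\Omega)=0\ \text{ for all }u,\qquad a=\sum_u\frac{\dim P_u^-}{|\Pi_u|}.\]
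The sum is over the orbits of vertices whose stabiliser belongs to $\pi$.
\end{defn}

The aim of this section is the following theorem.

\begin{thm}\label{ThmHom}
For every hermitian module $P$ there are homomorphisms $\varphi_a\colon U(P)\to\Z$, $a\in\Q$, such that the following hold for every orthogonal decomposition $P\cong P'\oplus\HH$.
\begin{enumerate}
\item Each $\varphi_a$ vanishes on $U(P')$.
\item If $P'$ is $\Omega$-positive of type $a'$, then $\varphi_a(\id_{P'}\oplus\theta)$ is $1$ for $a=a'$ and $0$ otherwise.
\end{enumerate}
\end{thm}

\subsection{Frames}

An element $\beta=(x,w)\in T\times\R$ has \emph{position} $x$ and \emph{weight} $w$. We think of it as a ball of possibly negative radius, and set
\[(x,w)\leq(x',w')\quad\Longleftrightarrow\quad d(x,x')\leq w'-w.\]
We write $\beta+r=(x,w+r)$ and $\beta^\sharp=(x,-w)$, so that $\sharp$ reverses the order.

Any two elements have a least upper bound, or \emph{join}. Indeed, if $(x,w)$ and $(x',w')$ are incomparable, there is a point $c\in[x,x']$ with $d(x,c)+w=d(x',c)+w'=:\rho$. For each $y\in T$ the point $c$ lies on $[y,x]$ or on $[y,x']$. Hence $\max(d(y,x)+w,\,d(y,x')+w')=d(y,c)+\rho$, and $(c,\rho)$ is the join.

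\begin{defn}
A \emph{frame} $F$ on a finitely generated $\C[\Pi]$-module $P$ is a decomposition $P=\bigoplus_{\beta\in T\times\R}F_\beta$ into finite-dimensional subspaces with $\gamma F_\beta=F_{\gamma\beta}$. Its \emph{support} is the set of $\beta$ with $F_\beta\neq0$. We write $F_{\leq\beta}:=\bigoplus_{\alpha\leq\beta}F_\alpha$.
\end{defn}

Since $P$ is finitely generated, the support is a finite union of orbits. In particular it has only finitely many elements below any given $\beta$.

\begin{lem}\label{LemSubmodule}
Let $\tilde F$ be a frame on $\tilde P$ and let $P\subseteq\tilde P$ be a finitely generated submodule. Then there is a frame $F$ on $P$ with $F_{\leq\beta}=P\cap\tilde F_{\leq\beta}$ for all $\beta$.
\end{lem}

\begin{proof}
Let $J$ be the set of joins of non-empty finite subsets of the support of $\tilde F$. It is closed under joins and has finitely many elements below any given $\beta$. Put $D_\beta:=P\cap\tilde F_{\leq\beta}$. For $\beta\in J$ let $F_\beta$ be a complement of $\sum_{\alpha\in J,\,\alpha<\beta}D_\alpha$ in $D_\beta$. As stabilisers are finite, these complements can be chosen equivariantly. For $\beta\notin J$ put $F_\beta=0$.

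By induction $D_\beta=\sum_{\alpha\leq\beta}F_\alpha$ for $\beta\in J$. This then holds for all $\beta$, since a non-zero element of $D_\beta$ lies in $D_\alpha$, where $\alpha\leq\beta$ is the join of the indices of its non-zero $\tilde F$-components. It remains to show that the sum of the $F_\beta$ is direct.

Suppose that there is a relation $p_1+\dots+p_m=0$ with $m\geq1$, $0\neq p_i\in F_{\beta_i}$ and distinct $\beta_i=(x_i,w_i)$. Choose one for which the join $\beta=(c,\rho)\in J$ of the $\beta_i$ is minimal. By the definition of $F_\beta$, no $\beta_i$ equals $\beta$. Call $(x,w)\leq\beta$ \emph{extremal} if $d(x,c)+w=\rho$. An extremal element other than $\beta$ has $x\neq c$, and we call the component of $T\setminus\{c\}$ containing $x$ its \emph{direction}. At least one $\beta_i$ is extremal, because $\beta$ is the least upper bound. If $(x,w)\leq\beta_i$ is extremal, then equality holds throughout
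\[d(x,c)+w\leq d(x,x_i)+w+d(x_i,c)\leq w_i+d(x_i,c)\leq\rho.\]
Hence $\beta_i$ is extremal and $x_i\in[x,c]$, so $\beta_i$ and $(x,w)$ have the same direction.

Let $\Delta$ be the direction of some extremal $\beta_i$, and let $q$ be the sum of those $p_i$ for which $\beta_i$ is extremal of direction $\Delta$. Every extremal index of a non-zero $\tilde F$-component of $q$ has direction $\Delta$. But $-q$ is the sum of the remaining $p_i$, so no such index has direction $\Delta$. Therefore there are no such indices, and $q\in D_{\beta-r}$ for some $r>0$. It follows that $q$ is a sum of elements of spaces $F_\alpha$ with $\alpha\leq\beta$ not extremal.

Equating the two expressions for $q$ gives a non-trivial relation in which each index is either not extremal, or extremal of direction $\Delta$. Let $c'\in\Delta$ be at distance $r'$ from $c$. For small $r'>0$ all these indices are at most $(c',\rho-r')<\beta$. This contradicts minimality.
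\end{proof}

Finitely generated free modules evidently have frames, so by the lemma all finitely generated projective modules do. For frames on $P$ we define a preorder and a shift by
\[F\leq F'\iff F'_{\leq\beta}\subseteq F_{\leq\beta}\text{ for all }\beta,\qquad (F+r)_{\beta+r}:=F_\beta.\]
Thus $F\leq F'+r$ means that $F'_\beta\subseteq F_{\leq\beta+r}$ for all $\beta$. For any two frames this holds once $r$ is large, as there are only finitely many orbits to check. We call $F$ and $F'$ \emph{$r$-close} if $F\leq F'+r$ and $F'\leq F+r$.

Applying Lemma~\ref{LemSubmodule} to the diagonal in $P\oplus P$ with the frame $F\oplus F'$, we obtain a frame $F\vee F'$ with
\[(F\vee F')_{\leq\beta}=F_{\leq\beta}\cap F'_{\leq\beta}.\]
This is a least upper bound of $F$ and $F'$. It is unique up to replacement by a $0$-close frame, and any choice will do in what follows.

Now let $P$ be a hermitian module. For every frame we have $P^\vee=\bigoplus_\beta F_\beta^*$, since the support consists of finitely many orbits with finite stabilisers. So there is a \emph{dual frame} $F^\sharp$, with
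\[F^\sharp_{\beta^\sharp}:=\{p\in P\mid b(F_\alpha,p)=0\text{ for all }\alpha\neq\beta\}.\]
The relation $F\leq F'$ says that $b(F'_\beta,F^\sharp_{\alpha^\sharp})=0$ unless $\alpha\leq\beta$. From this and the definition we read off
\[F^{\sharp\sharp}=F,\qquad (F+r)^\sharp=F^\sharp-r,\qquad F\leq F'\iff F'^\sharp\leq F^\sharp.\]

\subsection{The Complex and its Connectivity}

Let $\delta>0$. We define a $2$-complex $\calX_\delta(P)$ whose vertices are the frames satisfying
\[F^\sharp\leq F\leq F^\sharp+2\delta.\]
Two distinct vertices are joined by an edge if they are $\delta$-close, and a $2$-cell is attached along every closed edge path of length at most four. The group $U(P)$ acts on this complex.

\begin{thm}\label{ThmConnectivity}
For every hermitian module $P$ and every $\delta>0$ the complex $\calX_\delta(P)$ is non-empty, connected and simply-connected.
\end{thm}

\begin{proof}
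Call a frame \emph{large} if $F^\sharp\leq F$, and let $\calX^+\supseteq\calX_\delta(P)$ be the complex built in the same way from all large frames. Any frame becomes large after a sufficient shift, and any frame above a large frame is large.

Given finitely many large frames $F_i$ and any frame $E$, consider the large frames $F_i\vee(E+j\delta)$ for $j\in\Z$. We can take them to be $F_i$ for $j\ll0$ and $E+j\delta$ for $j\gg0$. Changing $j$ by one, or replacing $F_i$ by a $\delta$-close frame, gives a $\delta$-close frame. Hence any two vertices of $\calX^+$ are connected, and any edge loop is contracted by a grid of possibly degenerate squares. So $\calX^+$ is connected and simply-connected.

To pass to $\calX_\delta(P)$, put
\[\Phi(F):=(F-\delta)\vee(F^\sharp+\delta)=L\vee L^\sharp,\qquad\text{where }L=F-\delta.\]
For large frames this operation has the following properties.
\begin{enumerate}
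\item[(a)] $\Phi(F)$ is large, since $\Phi(F)^\sharp\leq L^\sharp\leq\Phi(F)$.
\item[(b)] $\Phi(F)$ is $\delta$-close to $F$, since $F-\delta\leq\Phi(F)\leq F+\delta$.
\item[(c)] If $F$ and $F'$ are $\delta$-close, then so are their duals, and hence so are $\Phi(F)$ and $\Phi(F')$.
\item[(d)] If $F\leq F^\sharp+2r$, then $\Phi(F)\leq\Phi(F)^\sharp+2r'$ for $r'=\max(r-\delta,\delta)$.
\end{enumerate}
For (d), note that $L\leq L^\sharp+2r'$ and $L^\sharp\leq L+2r'$. So $\Phi(F)$ lies below both $L^\sharp+2r'$ and $L+2r'$. Dualising shows that $L$ and $L^\sharp$ both lie below $\Phi(F)^\sharp+2r'$, as required.

By (a) and (d), $\Phi$ preserves the vertex set of $\calX_\delta(P)$, and any finite set of large frames is carried into it by some iterate $\Phi^l$. By (c), a path or combinatorial nullhomotopy in $\calX^+$ is therefore carried to one in $\calX_\delta(P)$. By (b) and (c), a vertex or edge loop of $\calX_\delta(P)$ is homotopic within $\calX_\delta(P)$ to its image under $\Phi^l$. The theorem follows.
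\end{proof}

\subsection{Clusters}

Fix a hermitian module $P$. If $\Pi_1\leq\Pi$ is torsion-free of finite index, then for any frame
\[\sum_{\beta\bmod\Pi}\frac{\dim F_\beta}{|\Pi_\beta|}=\frac{\dim(\C\otimes_{\C[\Pi_1]}P)}{[\Pi:\Pi_1]}.\]
So the number of orbits in the support is bounded independently of the frame. As the action on $T$ is proper and cocompact, there is an integer $\kappa\geq1$ such that the support of any frame on $P$ has at most $\kappa/4$ elements with position in any given closed ball of radius one. We choose $\delta>0$ with $3\kappa^2\delta\leq1/10$, and put $\eta:=3\kappa\delta$ and $\calX:=\calX_\delta(P)$.

On the set of positions of the support of a frame $F$, consider the equivalence relation generated by $d(x,x')\leq\eta$. Its classes are the \emph{clusters} of $F$. Using the positions of two frames together we obtain their \emph{joint clusters}. A cluster or joint cluster has at most $\kappa$ points, since otherwise $\kappa+1$ of its points would lie within distance $\kappa\eta\leq1$ of one of them. So it has diameter at most $1/10$ and finite stabiliser. For $Z\subseteq T$ let $F_Z$ be the sum of the $F_\beta$ with position in $Z$.

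\begin{prop}\label{PropClusters}
Let $F$ and $F'$ be $\delta$-close vertices of $\calX$.
\begin{enumerate}
\item For every cluster $Z$ of $F$ the form $b$ is non-degenerate on $F_Z$. In particular the $\Pi_Z$-representation $F_Z^-$ is defined.
\item For every joint cluster $Y$ there is an isomorphism of $\Pi_Y$-representations
\[\bigoplus_{Z\subseteq Y}F_Z^-\cong\bigoplus_{Z'\subseteq Y}(F'_{Z'})^-,\]
where $Z$ and $Z'$ run over the clusters of $F$ and $F'$, and the negative parts are chosen equivariantly.
\end{enumerate}
\end{prop}

\begin{proof}
The four frames $F,F',F^\sharp,F'^\sharp$ are pairwise $3\delta$-close. Let $S$ be the union of their supports, and draw an arrow $\beta\to\alpha$ in $S$ whenever $\alpha\leq\beta+3\delta$. By a \emph{class} we mean a strongly connected component of this directed graph. The involution $\sharp$ reverses arrows, so it permutes the classes.

We claim that the positions of a class lie in a single joint cluster. Consider a directed cycle through $m$ distinct elements. The weights cancel when we add the inequalities for its arrows, so the distances between successive positions sum to at most $3\delta m$. Suppose $m>\kappa$. Any $\kappa$ consecutive steps pass through $\kappa+1$ distinct elements of $S$, and so have total length greater than one. Averaging over the cycle gives total length greater than $m/\kappa\geq3\delta m$, which is impossible. Thus $m\leq\kappa$ and each step has length at most $\eta$. Every arrow within a class lies on such a cycle, which proves the claim. In particular classes are finite.

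Call a matrix indexed by $S$ \emph{triangular} if its entry from $\beta$ to $\alpha$ vanishes unless there is a directed path from $\beta$ to $\alpha$. Let $A^0$ be obtained from a triangular matrix $A$ by keeping only the entries within classes. Then $(AB)^0=A^0B^0$. The matrix of $\id_P$ with respect to any two of our four frames is triangular and has a triangular inverse. Its diagonal block at each class is therefore invertible.

The form $b$ identifies $F^\sharp_\alpha$ with the conjugate dual of $F_{\alpha^\sharp}$. Under this identification the matrix $B$ of $\id_P$ from $F$ to $F^\sharp$ is the Gram matrix of $b$. Similarly $B^0$ is the Gram matrix of the invariant hermitian form $b^0$ which keeps the pairing of $F_\beta$ with $F_\alpha$ exactly when $\beta$ and $\alpha^\sharp$ are in the same class. If $Y$ is a finite union of joint clusters, the elements of $S$ over $Y$ form a finite $\sharp$-invariant union of classes. Hence:
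\begin{quote}
$(*)$\quad Every hermitian form on $F_Y$ whose Gram matrix is triangular, with the same diagonal blocks as $B$, is non-degenerate. These forms constitute a convex set.
\end{quote}

First apply $(*)$ to the pair $(F,F)$, whose joint clusters are the clusters of $F$. This gives (1). It also shows, for a finite union $Y$ of clusters of $F$, that we can scale the pairings between different clusters down to zero through non-degenerate invariant forms. So $F_Y^-\cong\bigoplus_{Z\subseteq Y}F_Z^-$, and likewise for $F'$.

Now apply $(*)$ to the pair $(F,F')$ and a joint cluster $Y$. It shows that $F_Y^-$ is also the negative part of $(F_Y,b^0)$, and likewise for $F'$ and the corresponding form $b'^0$ with Gram matrix $B'^0$. Let $A$ be the matrix of $\id_P$ from $F$ to $F'$. Its adjoint $A^*$ is the matrix of $\id_P$ from $F'^\sharp$ to $F^\sharp$, and $B=A^*B'A$. Hence $B^0=(A^0)^*B'^0A^0$. So $A^0$ restricts to a $\Pi_Y$-equivariant isometry $(F_Y,b^0)\cong(F'_Y,b'^0)$, which proves (2).
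\end{proof}

\subsection{Proof of Theorem~\ref{ThmHom}}

Let $F$ be a vertex of $\calX$. A cluster $Z$ of $F$ is \emph{visible} if $\Hom_{\Pi_Z}(F_Z^-,\Omega)\neq0$. When $\Pi_Z$ is trivial this just means $F_Z^-\neq0$.

We call $F$ \emph{critical} if it has a cluster $Z_0$ in the interior of $I$ such that $\dim F_{Z_0}^-=1$ and no cluster outside the orbit of $Z_0$ is visible. Such a $Z_0$ is itself visible, and hence unique. For critical $F$ we put
\[x(F):=\min Z_0\in(0,1),\qquad a(F):=\sum_Z\frac{\dim F_Z^-}{|\Pi_Z|},\]
where the sum is over the orbits of clusters whose stabiliser belongs to $\pi$.

\begin{lem}\label{LemCritical}
Let $F$ be critical with $x(F)\in[1/4,3/4]$ and let $F'$ be adjacent to $F$. Then $F'$ is critical, $a(F')=a(F)$ and $|x(F')-x(F)|\leq1/10$.
\end{lem}

\begin{proof}
For a joint cluster $Y$ let $E_Y$ be the representation in Proposition~\ref{PropClusters}~(2). The joint cluster $Y_0\supseteq Z_0$ lies in the interior of $I$. Any other cluster of $F$ in $Y_0$ has trivial stabiliser and is not a translate of $Z_0$, so it has zero negative part. Hence $\dim E_{Y_0}=1$. So exactly one cluster $Z_0'\subseteq Y_0$ of $F'$ is visible, and its negative part is a line.

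Let $Y$ be a joint cluster outside the orbit of $Y_0$. By Frobenius reciprocity, $\Hom_{\Pi_Y}(E_Y,\Omega)$ vanishes if and only if $Y$ contains no visible cluster of $F$, and the same holds for $F'$. So $Y$ contains no visible cluster of either frame. Therefore $F'$ is critical, and the estimate follows from the bound on the diameter of $Y_0$.

Finally, a cluster $Z\subseteq Y$ of either frame with non-zero negative part has $\Pi_Z\neq1$, as it is not visible. Since $\Pi_Z\leq\Pi_Y$, one of these groups belongs to $\pi$ if and only if the other does. The orbit of $Y$ thus contributes the same amount to $a(F)$ and $a(F')$, namely $\dim E_Y/|\Pi_Y|$ if $\Pi_Y$ belongs to $\pi$ and zero otherwise. The orbit of $Y_0$ contributes to neither.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmHom}]
Define a $U(P)$-invariant function from the vertices of $\calX$ to $\R/\Z$ by
\[f_a(F):=\begin{cases}2x(F)-\frac12&\text{if $F$ is critical, $a(F)=a$ and $x(F)\in[\frac14,\frac34]$,}\\0&\text{otherwise.}\end{cases}\]
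The first expression vanishes in $\R/\Z$ at both ends of the interval. So by Lemma~\ref{LemCritical} the increment of $f_a$ along an oriented edge has a representative in $[-1/5,1/5]$. Around a closed path of length at most four these representatives sum to an integer of absolute value less than one, hence to zero. By Theorem~\ref{ThmConnectivity} they are the increments of a real-valued lift $\tilde f_a$ of $f_a$. For $A\in U(P)$ the integer
\[\varphi_a(A):=\tilde f_a(AF)-\tilde f_a(F)\]
is independent of $F$, and so $\varphi_a$ is a homomorphism.

For $x\in I$ let $E^x$ be the frame on $\HH$ which places $\gamma\otimes\C^2$ at $(\gamma x,0)$. It equals its dual, $E^x$ and $E^{x'}$ are $|x-x'|$-close, and $\theta E^0=E^1$.

For (1), let $A\in U(P')$. By Theorem~\ref{ThmConnectivity} there is an edge path $F_0,\dots,F_m=AF_0$ in $\calX_\delta(P')$. The frames $F_i\oplus E^1$ form a path in $\calX$. For each of them, the negative part at the cluster $Z$ containing the vertex $v$ contains a non-zero free $\C[\Pi_Z]$-module coming from $\HH$. So $Z$ is visible, and it does not lie in the interior of an edge. No frame on the path is critical, and therefore $\varphi_a(A)=0$.

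For (2), let $F'$ be the self-dual frame with $F'_{(u,0)}=P'_u$. As $x$ runs from $0$ to $1$ in steps of size at most $\delta$, the frames $F'\oplus E^x$ form a path from a vertex of $\calX$ to its image under $\id\oplus\theta$. For $x\in[1/4,3/4]$ all clusters are single points, and the frame is critical with invariants $x$ and $a'$. For other $x$ it has no position in $[1/4,3/4]$, so every $f_a$ vanishes on it. Thus $\tilde f_{a'}$ increases by one along the path, and all other $\tilde f_a$ are constant.
\end{proof}

\section{Homological Instability for Unitary Groups}\label{SecUnitary}

From now on $\pi$ and $\Pi$ are the groups in \eqref{EqGroup}, and $\eps=\pm1$. Group rings carry the involution $\overline\gamma=\gamma^{-1}$. We use quadratic modules $(M,\lambda,\mu)$ as in \cite[Sec.~3.1]{Friedrich}, with form parameter $\Lambda_{\min}=\{r-\eps\overline r\}$, but written as left modules with $\lambda$ linear in the first variable. The module $H$ has a basis $e,f$ with $\lambda(e,f)=1$, $\lambda(e,e)=\lambda(f,f)=0$ and $\mu(e)=\mu(f)=0$. Direct sums of forms are orthogonal.

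Let $\omega\in\C$ be a primitive cube root of unity and $K=\Q(\omega)$. Put $\nu=1$ if $\eps=1$ and $\nu=\omega-\overline\omega$ if $\eps=-1$, so that $\overline\nu=\eps\nu$. An orthogonal summand $M$ of $H^g$ over the integral group ring of a subgroup of $\Pi$ gives a hermitian module $M_\C$: extend scalars to $\C[\Pi]$, and let $b$ be $\nu^{-1}$ times the coefficient of $1$ in $\lambda$. Then $H_\C=\HH$, and $\theta$ is induced by the automorphism $e\mapsto te$, $f\mapsto tf$ of $H$ over $\Z[\Pi]$.

\begin{thm}\label{ThmPositive}
There is a non-zero representation $\Omega$ of $\Pi$ with the following property. For all integers $0\leq a<g$ there is a quadratic module $M_{g,a}$ over $\Z[\pi*\pi']$ such that $M_{g,a}\oplus H\cong H^g$ and $(M_{g,a})_\C$ is $\Omega$-positive of type $a$.
\end{thm}

We first construct the case $g=2$ rationally and then make it integral.

\subsection{A Rational Decomposition}

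The element $z$ is central in $\pi$, so
\[\Q[\pi]=\Q[\pi/\langle z\rangle]\times R,\qquad R:=\Q[\pi]/(1+z+z^2).\]
We regard $R$ as a $K$-algebra via $\omega\mapsto z$. Let $R_0$, $R_1$, $R_2$ be the corresponding factors of $\Q[C]$, $\Q[G_1]$, $\Q[G_2]$. The group $G$ has two representations $\rho_\pm$ on the space with basis $v_j$, $j\in\Z/3$, given by
\[xv_j=v_{j+1},\qquad yv_j=\omega^jv_j,\qquad zv_j=\omega v_j,\qquad\sigma v_j=\pm v_{-j}.\]
They are unitary, absolutely irreducible, and distinguished by the trace of $\sigma$. Since $\dim_KR_i=18$ for $i=1,2$, they identify $R_i$ with $M_3(K)\times M_3(K)$, and the involution with conjugate transposition. Let $c_i\in R_i$ be the central element which acts as $\pm1$ in $\rho_\pm$.

For a self-adjoint unit $r$ let $\form r$ be the $\eps$-hermitian form of rank one with Gram matrix $\nu r$. Dividing Gram matrices by $\nu$ turns forms on free $R_i$-modules of rank $m$ into pairs of hermitian forms of dimension $3m$ over $K$. Write $h$ for the hyperbolic hermitian plane over $K$. In the factor $\rho_\pm$, the forms $H$, $\form{c_i}$ and $\form\sigma$ become $h^3$, $(\pm1)^{\oplus3}$ and $(\pm1)\oplus h$ respectively. Hence
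\begin{equation}\label{EqRelation}
\form\sigma^3\cong H\oplus\form{c_i}\quad\text{over }R_i,\qquad i=1,2.
\end{equation}
Adding $\form{-c_2}$ to the second of these gives $\form\sigma^3\oplus\form{-c_2}\cong H^2$. So there are isometric embeddings
\[\iota_1\colon H\to\form\sigma^3\ \text{ over }R_1,\qquad\iota_2\colon\form\sigma^3\to H^2\ \text{ over }R_2,\]
with orthogonal complements $\form{c_1}$ and $\form{-c_2}$. As $\sigma$ lies in the amalgamated subgroup, we can compose them over $R$.

Let $j_0\colon H\to H^2$ be the standard inclusion. Let $j\colon H\to H^2$ be the embedding over $\Q[\pi]$ which is $\iota_2\iota_1$ over $R$ and $j_0$ over the other factor. Its orthogonal complement is
\begin{equation}\label{EqComplement}
H_{\Q[\pi/\langle z\rangle]}\oplus\form{c_1}\oplus\form{-c_2}.
\end{equation}

\subsection{Proof of Theorem~\ref{ThmPositive}}

We use the strong approximation theorem \cite[Thm.~7.12]{PR} in the following form. If a simply-connected semisimple group over $\Q$ has no $\Q$-simple factor with compact group of real points, then its rational points are dense in its points over the finite adeles.

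\begin{prop}\label{PropIntegral}
There is a quadratic module $M$ over $\Z[\pi]$ such that $M\oplus H\cong H^2$ and $\Q\otimes M$ is isomorphic to \eqref{EqComplement}.
\end{prop}

\begin{proof}
For $i=1,2$ let $\SU_i$ be the $\Q$-group of isometries of $H^2$ over $R_i$ with determinant one in both matrix factors. It is a product of two copies of the special unitary group of $h^6$, with real points $\SU(6,6)^2$. So strong approximation applies to it. We let it act on $H^2$ over $\Q[G_i]$, by the identity on the other factor.

Let $p$ be a prime. Over $K\otimes\Q_p$, non-degenerate hermitian forms are classified by rank and determinant modulo norms. So $(1)^{\oplus4}\cong h^2$ there, and hence $\form\sigma^4\cong H^2$ over $R_0\otimes\Q_p$. This gives an isometric embedding $k_p\colon\form\sigma^3\to H^2$ over $R_0\otimes\Q_p$. By Witt's theorem there are isometries $A_{i,p}$ of $H^2$ over $R_i\otimes\Q_p$ with
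\[\iota_2=A_{2,p}k_p,\qquad k_p\iota_1=A_{1,p}j_0.\]
The orthogonal complements of the images of $k_p$ and $j_0$ are non-zero in both matrix factors. Adjusting the determinants there, we may assume $A_{i,p}\in\SU_i(\Q_p)$. We obtain
\[j=A_{2,p}A_{1,p}j_0\quad\text{over }\Q_p[\pi].\]

Choose a multiple $N$ of $6$ such that $j$ is defined over $\Z[1/N][\pi]$. By strong approximation there are $A_i\in\SU_i(\Q)$ with entries in $\Z[1/N][G_i]$ which are as close as we like to $A_{i,p}$ for all $p\mid N$. Their inverses are their adjoints, so they also have entries in $\Z[1/N][G_i]$. Consider the isometric embedding
\[j':=A_1^{-1}A_2^{-1}j.\]
Its entries are supported in a finite subset of $\pi$ which does not depend on the $A_i$. Its coefficients lie in $\Z[1/N]$ and are $p$-adically close to those of $j_0$ for all $p\mid N$. For a sufficiently good approximation, $j'$ is therefore defined over $\Z[\pi]$ and congruent to $j_0$ modulo $2$.

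It remains to check $\mu$. Write $j'(e)$ or $j'(f)$ as $\sum_l(a_le_l+b_lf_l)$. The value of $\mu$ on it is represented by $r=\sum_la_l\overline{b_l}$, and $r+\eps\overline r=0$ because $j'$ preserves $\lambda$. The congruence gives $r=2r'$ with $r'\in\Z[\pi]$, and so $r=r'-\eps\overline{r'}\in\Lambda_{\min}$. Thus $j'$ is a morphism of quadratic modules, and we let $M$ be its orthogonal complement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmPositive}]
Let $\chi_\pm$ be the characters of $C$ with $z\mapsto\omega$ and $\sigma\mapsto\pm1$. Over $\C$ we have
\[\rho_+|_C=2\chi_++\chi_-,\qquad\rho_-|_C=\chi_++2\chi_-.\]
The sums of countably many copies of $\rho_+$ and of $\rho_-$ are therefore isomorphic over $C$. They glue to a representation $\Omega$ of $\pi$ with
\[\Omega|_{G_1}=\rho_+^{\oplus\infty},\qquad\Omega|_{G_2}=\rho_-^{\oplus\infty}.\]
We extend it to $\Pi$ by letting $\pi'$ act in the same way and $t$ act trivially.

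Let $M$ be as in Proposition~\ref{PropIntegral}. By \eqref{EqComplement}, $M_\C$ is the orthogonal sum of the hermitian modules induced from
\[P_1=\C\otimes_\Q\bigl(H_{\Q[G_1/\langle z\rangle]}\oplus\form{c_1}\bigr)\quad\text{and}\quad P_2=\C\otimes_\Q\form{-c_2},\]
where $\form{c_1}$ and $\form{-c_2}$ are now taken over $R_1$ and $R_2$. We place these at the vertices of $T$ with stabilisers $G_1$ and $G_2$.

On the $\rho_+$-isotypic part of $P_1$ we have $z=\omega$ and $c_1=1$, so $b(p,p)$ is the coefficient of $1$ in $p\overline p$. This is positive for $p\neq0$. The same holds on the $\rho_-$-isotypic part of $P_2$, where $-c_2=1$. Hence $\Hom_{G_i}(P_i^-,\Omega)=0$. Both $P_i$ have signature zero, and their dimensions are $72$ and $36$. So $M_\C$ is $\Omega$-positive of type $(36+18)/54=1$.

The copy $M'$ of $M$ over $\Z[\pi']$ is likewise $\Omega$-positive, of type $0$. Extend scalars to $\Z[\pi*\pi']$ and put
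\[M_{g,a}:=M^a\oplus(M')^{g-1-a}.\]
This is $\Omega$-positive of type $a$. Repeated use of $M\oplus H\cong H^2\cong M'\oplus H$ gives $M_{g,a}\oplus H\cong H^g$.
\end{proof}

\subsection{Homological Instability}

From now on $\varphi_a$ denotes the homomorphism of Theorem~\ref{ThmHom} for this $\Omega$ and for $P=\HH^g$.

\begin{proof}[Proof of Theorem~A]
For $0\leq a<g$ let $\theta_a\in U(H^g)$ be $\id\oplus\theta$ with respect to $H^g\cong M_{g,a}\oplus H$, with scalars extended to $\Z[\Pi]$. By Theorem~\ref{ThmHom} the matrix $(\varphi_a(\theta_{a'}))$ is the identity, and all $\varphi_a$ vanish on $U(H^{g-1})$. Applied with $g+1$ in place of $g$, this gives the bound on the cokernel.

Let $\theta_*$ be $\id\oplus\theta$ with respect to $H^g=H^{g-1}\oplus H$. As $g\geq2$ it fixes a copy of $H$, so $\varphi_a(\theta_*)=0$. The $g$ classes $[\theta_a]-[\theta_*]$ are therefore linearly independent in $H_1(U(H^g);\Q)$. Since $M_{g,a}\oplus H\cong H^{g-1}\oplus H$, the elements $\theta_a$ and $\theta_*$ become conjugate in $U(H^{g+1})$. So these classes lie in the kernel.
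\end{proof}

\section{Homological Instability for Moduli Spaces of High Dimensional Manifolds}

Let $n\geq3$ and $\eps=(-1)^n$. We realise the automorphisms $\theta_a$ by diffeomorphisms which slide a summand $\Sp^n\times\Sp^n$ around a loop. To reach all degrees we multiply them by families with disjoint support, which are detected by Pontryagin classes.

Let $V\subset\R^{2n}$ be a smooth regular neighbourhood of a finite connected $2$-complex with fundamental group $\pi*\pi'$. Put
\[N_1:=(\Sp^2)^{n-2}\times\Sp^1,\qquad N_2:=(\Sp^2)^{n-1},\qquad Q_j:=N_j\times\D^{4-j},\]
and form the boundary connected sums
\[Q:=Q_1\natural Q_2,\qquad W:=V\natural Q.\]
Products of spheres embed as hypersurfaces in Euclidean space, so $W$ embeds in $\R^{2n}$. Its boundary is connected, and $\pi_1(W)=\Pi$ with $t$ coming from $N_1$. We write $X_g:=W\#W_g$. We fix a stable framing of $W$ which on each $Q_j$ is the product of the standard stable framings, and extend it over $X_g$.

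The manifold $W$ is homotopy equivalent to the wedge of the $2$-complex, $N_1$ and $N_2$. Each of these can be pushed into the boundary, the first by general position. Hence
\begin{equation}\label{EqBoundary}
\id_W\text{ is homotopic to a map with image in }\partial W.
\end{equation}

\subsection{Characteristic Classes}\label{SecClasses}

Take the basepoint in $\partial W$. By \eqref{EqBoundary} the group $\Diff_\partial(X_g)$ acts trivially on $\pi_1(X_g)=\Pi$. So it acts by $\Z[\Pi]$-linear isometries of the intersection form on
\[H_n(X_g;\Z[\Pi])=H_n(W;\Z[\Pi])\oplus H^g.\]
Again by \eqref{EqBoundary}, the first summand is the radical of this form. The action on the quotient gives a homomorphism $\pi_0\Diff_\partial(X_g)\to U(\HH^g)$, and hence classes
\[\varphi_a\in H^1(B\Diff_\partial(X_g);\Q).\]
A stabilised diffeomorphism fixes the new copy of $H$. So Theorem~\ref{ThmHom}~(1) gives
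\begin{equation}\label{EqVanish}
s^*\varphi_a=0.
\end{equation}

Let $E\to B=B\Diff_\partial(X_g)$ be the universal bundle, with boundary $B\times\partial W$. For $q\leq2$ the map $H^q(X_g;\Q)=H^q(W;\Q)\to H^q(\partial W;\Q)$ is injective by \eqref{EqBoundary}. So in the rows $q\leq2$ the rational Serre spectral sequence of $E$ has trivial coefficient systems and injects into that of $B\times\partial W$. It therefore has no differentials among these rows, and every rational class of degree at most two on $X_g$ extends to $E$.

The pullback of the top-dimensional class of $N_j$ along the collapse map $X_g\to N_j$ is a product of such classes. We choose an extension $\alpha_j\in H^{2n-4+j}(E;\Q)$ of it. The vertical tangent bundle is stably trivialised over $B\times\partial W$, so it has a relative Pontryagin class $p_1\in H^4(E,B\times\partial W;\Q)$. Integration along the fibre defines
\[y_j:=\int_{X_g}p_1\,\alpha_j\in H^j(B;\Q),\qquad j=1,2.\]

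\begin{lem}\label{LemFamilies}
Let $j\in\{1,2\}$ and let $D$ be a closed round disc in the interior of $\D^{4-j}$. There is a based map $\Sp^j\to B\Diff_\partial(N_j\times D)$ such that, for every $g$, the class $y_j$ is non-zero on its composite with the map to $B\Diff_\partial(X_g)$.
\end{lem}

\begin{proof}
Let $L$ be an oriented $3$-plane bundle over $\Sp^4$ with $p_1(L)\neq0$. Pull it back along the map $\Sp^j\times D\to\Sp^4$ of degree one which collapses a neighbourhood of $(\Sp^j\times\partial D)\cup(\{*\}\times D)$. Write $N_j=\Sp^2\times N_j'$, and let $Z$ be the product of $N_j'$ with the sphere bundle of this pullback. Then $Z\to\Sp^j$ is a smooth bundle with fibre $N_j\times D$, trivialised near the boundary and over the basepoint. This defines the map.

Extend $Z$ trivially to an $X_g$-bundle over $\Sp^j$, and extend $Z\to\Sp^4$ by the constant map. The vertical tangent bundle of a sphere bundle is stably the pullback of the vector bundle defining it. By our choice of stable framing, the vertical tangent bundle of the $X_g$-bundle is thus stably the pullback of $L$, compatibly with the trivialisations over the boundary. Since $Z$ fibres over $\Sp^j\times D$ with fibre $N_j$, we get
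\[\langle y_j,[\Sp^j]\rangle=\pm\langle p_1(L),[\Sp^4]\rangle\cdot\langle\alpha_j,[N_j]\rangle\neq0.\qedhere\]
\end{proof}

\subsection{Proof of Theorem~B}

\begin{lem}\label{LemRealise}
For $0\leq a<g$ there is a compact manifold $V_a$ with boundary $\partial V$ and a diffeomorphism $V_a\#W_1\cong V\#W_g$, relative to the boundary, which induces the decomposition $M_{g,a}\oplus H\cong H^g$ on $H_n(-;\Z[\pi*\pi'])$.
\end{lem}

\begin{proof}
As $n\geq3$ we have $H_n(V\#W_g;\Z[\pi*\pi'])=H^g$. The standard spheres also span a copy of $H^g$ in the quadratic module of immersed $n$-spheres with trivial normal bundle; see \cite[Thm.~5.2]{Wall} or \cite[Sec.~4.1]{Friedrich}. So the basis of the summand $H$ complementary to $M_{g,a}$ is represented by two such immersions, with vanishing self-intersection invariants and with intersection number $1$ in the group ring. By the Whitney trick they are regularly homotopic to embeddings meeting transversely in one point. A neighbourhood of their union is $W_1$ with an open disc removed. Replacing it by a disc gives $V_a$.
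\end{proof}

\begin{proof}[Proof of Theorem~B]
Write $k-1=r+2m$ with $r\in\{0,1\}$. Choose $r$ small discs in the interior of $\D^3$ and $m$ disjoint small discs in the interior of $\D^2$. They give disjoint submanifolds $N_j\times D\subset Q$, whose complement is connected and contains an embedded loop representing $t$.

Slide a small $2n$-disc once around this loop by an isotopy of $Q$ supported near the loop. Since $Q$ is orientable, we can arrange that the final diffeomorphism is the identity on the disc. Forming the connected sum with $W_1$ inside this disc, we obtain $\tau\in\Diff_\partial(Q\#W_1)$. Its support is disjoint from the submanifolds $N_j\times D$. So $\tau$ and the families of Lemma~\ref{LemFamilies} together define a bundle $\xi$, with fibre $Q\#W_1$ and trivialised boundary, over the $k$-manifold
\[\Sp^1\times Y,\qquad Y:=(\Sp^1)^r\times(\Sp^2)^m.\]

Let $g\geq1$ and put $V_*:=V\#W_{g-1}$. For $a\in\{0,\dots,g-1,*\}$ let $V_a\natural\xi$ be the fibrewise boundary connected sum of $\xi$ with the trivial $V_a$-bundle. Moving the summand $W_1$ from $Q$ into $V_a$ identifies its fibre as
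\[V_a\natural(Q\#W_1)\cong(V_a\#W_1)\natural Q\cong X_g,\]
relative to the boundary and to the submanifolds $N_j\times D$. So this bundle defines a class
\[z_a\in H_k(B\Diff_\partial(X_g);\Q).\]
We evaluate the classes $\psi_a:=\varphi_a\,y_1^r\,y_2^m$, $0\leq a<g$, on these.

On $H_n(V_a\natural Q;\Z[\Pi])\oplus H$ the diffeomorphism $\tau$ is the identity on the first summand, because the slide is isotopic to the identity on $V_a\natural Q$. It fixes the two spheres spanning $H$, and changes their paths to the basepoint by the loop. For a suitable direction of the slide, $\tau$ therefore induces $\id\oplus\theta$. After dividing by the radical, the first summand is the extension of scalars of $M_{g,a}$, or of $H^{g-1}$ if $a=*$. The monodromy along $Y$ fixes the summand $H$.

By Theorem~\ref{ThmHom} we conclude that, for $0\leq a,a'<g$, the class $\varphi_a$ of the bundle $V_{a'}\natural\xi$ is the generator coming from the first factor of $\Sp^1\times Y$ if $a=a'$, and is zero otherwise. If $g\geq2$ it is also zero for $V_*\natural\xi$.

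By Lemma~\ref{LemFamilies}, the restriction of $y_2$ to $Y$ is a linear combination of the generators of the $m$ factors $\Sp^2$ with all coefficients non-zero. If $r=1$, the restriction of $y_1$ is a non-zero multiple of the generator of the circle factor. Hence $y_1^ry_2^m$ is non-zero on $[Y]$. Altogether,
\begin{equation}\label{EqPairing}
\langle\psi_a,z_{a'}\rangle\neq0\iff a=a',\qquad\text{and}\qquad\langle\psi_a,z_*\rangle=0\ \text{ if }g\geq2.
\end{equation}

Applied to $X_{g+1}$, this shows that $\psi_0,\dots,\psi_g$ are linearly independent. They vanish on the image of $s_*$ by \eqref{EqVanish}. So the cokernel of $s_*$ has dimension at least $g+1$.

For $g\geq2$ it follows from \eqref{EqPairing} that the $g$ classes $z_a-z_*$ are linearly independent. Since $\partial W$ is connected, we may form the connected sum in $([0,1]\times\partial W)\#W_1$ over a point of $\partial V$. Stabilisation then turns $V_a\natural\xi$ into $(V_a\#W_1)\natural\xi$. For every $a\in\{0,\dots,g-1,*\}$ this bundle is isomorphic, relative to the boundary, to $(V\#W_g)\natural\xi$. Hence $s_*(z_a-z_*)=0$, and the kernel of $s_*$ has dimension at least $g$.
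\end{proof}

\begin{rmks}
\leavevmode
\begin{enumerate}
\item Theorem~B also holds with homeomorphisms in place of diffeomorphisms. The classes $\varphi_a$ depend only on the action on homology, and rational Pontryagin classes are defined for topological bundles. So the classes $\psi_a$ are defined for homeomorphism groups, and \eqref{EqVanish} and \eqref{EqPairing} hold for the same reasons, using the images of the $z_a$.
\item For $0\leq a<g$ the manifold $V_a$ does not split off $\Sp^n\times\Sp^n$, although $V_a\#W_1\cong V\#W_g$. Otherwise $\theta_a$ would fix a copy of $H$, contradicting $\varphi_a(\theta_a)=1$. Thus for every $g\geq 1$ the complex of embedded handles in $V\#W_g$, whose high connectivity is the main input in \cite{GRW1} and \cite{Friedrich}, has isolated vertices.
\end{enumerate}
\end{rmks}

\end{document}
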